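\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\pom}{{\partial\Omega}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Elliptic measure, homogenization and rectifiability]{Elliptic measure in a homogenizing medium detects uniform rectifiability above the homogenization scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the corkscrew open sets with Ahlfors regular boundary in which the elliptic measure of a homogenizing medium is weak-$A_\infty$ above the homogenization scale. They are the sets which, up to a boundary layer of that thickness, have uniformly rectifiable boundary and satisfy the weak local John condition. The coefficients are only measurable and may be periodic or random. The proof rests on a comparison of two elliptic measures under a square Carleson condition on the distance between the spaces of solutions. No closeness of the coefficients is required.
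\end{abstract}

\maketitle

\section{Introduction and notation}

Throughout, $\Omega\subset\R^{n+1}$, $n\ge2$, is an open set with nonempty boundary, $\delta(x)=\dist(x,\pom)$, and $\sigma=\HH^n|_{\pom}$. We consider two operators $L_i=-\dv A_i\nabla$, $i=0,1$. The matrices $A_i$ are real and measurable on $\R^{n+1}$, not necessarily symmetric, with $A_i\xi\cdot\xi\ge\lambda|\xi|^2$ and $|A_i|\le\lambda^{-1}$. The elliptic measure of $L_i$ in $\Omega$ with pole $p$ is $\omega_i^p$. In unbounded sets it represents the solutions that vanish at infinity.

The boundary is {\it Ahlfors regular} if $\sigma(B(x,r))\approx r^n$ for $x\in\pom$ and $0<r<\diam\pom$. The set $\Omega$ is {\it corkscrew} if each such $B(x,r)\cap\Omega$ contains a ball of radius $cr$. An Ahlfors regular set is {\it uniformly rectifiable} if, in each such ball, a fixed proportion of it lies in the image of an $n$-dimensional ball of radius $r$ under a map with a fixed Lipschitz constant. The {\it weak local John condition} asks that each $p\in\Omega$ be joined to every point $y$ in a fixed proportion of $\pom\cap B(p,C\delta(p))$ by a path along which $\delta$ is at least $c$ times the arc length to $y$.

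We measure the distance between $L_0$ and $L_1$ by their solutions. For a ball $B$, let $\alpha(B)\in[0,1]$ be the least number with the following property: if $\{i,j\}=\{0,1\}$ and $h$ is a bounded solution of $L_ih=0$ in $B$, then some solution of $L_jv=0$ in $\frac12B$ satisfies
\[
\fint_{\frac12B}|h-v|\le\alpha(B)\,\osc_Bh .
\]
Let $\WW$ be a decomposition of $\Omega$ into closed dyadic Whitney cubes $Q$ with centers $x_Q$. We write $\delta_Q=\delta(x_Q)$ and arrange that $c_n\delta_Q\le\diam Q\le\delta_Q/1000$. Put
\[
B_Q=B(x_Q,\delta_Q/2),\qquad \Delta_Q=\pom\cap B(x_Q,2\delta_Q),\qquad\alpha_Q=\alpha(B_Q).
\]
A {\it scale function} is a $\frac1{100}$-Lipschitz function $\rho$ on $\R^{n+1}$ that is either identically zero or everywhere positive. Our hypothesis on the coefficients is
\begin{equation}\label{H}
\sum_{\substack{Q\in\WW:\ x_Q\in B(x,R)\\ \delta_Q\ge\rho(x_Q)}}\alpha_Q^2\,\delta_Q^n\le MR^n\qquad\text{for all }x\in\pom,\ R>0.
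\end{equation}

For $F\subset\pom$ let $F^\rho=F\cup\{x\in\pom:\dist(x,F)<\rho(x)\}$. We say that an elliptic measure $\omega$ is {\it weak-$A_\infty$ above $\rho$} if there is $\theta\in(0,1)$ such that, for all $p\in\Omega$ with $\delta(p)<\diam\pom$ and all Borel sets $F\subset\pom$,
\begin{equation}\label{BL}
\sigma\big(B(p,\delta(p)/\theta)\setminus F\big)\le\theta\,\delta(p)^n\quad\Longrightarrow\quad\omega^p(F^\rho)\ge\theta .
\end{equation}
For $\rho\equiv0$ this is the Bennewitz--Lewis form of the usual weak-$A_\infty$ property (see Section \ref{secrect}), which is equivalent to solvability of the $L^q$ Dirichlet problem for some $q<\infty$.

Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega$ be a corkscrew open set with Ahlfors regular boundary, and let $\rho$ be a scale function with $\rho\le\diam\pom$ on $\pom$. Suppose that $A_0$ is constant and that \eqref{H} holds. Then the following are equivalent.
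\begin{itemize}
\item[(a)] $\omega_1$ is weak-$A_\infty$ above $\rho$.
\item[(b)] There is a corkscrew open set $\Omega'$, with $\{x\in\Omega:\delta(x)>\rho(x)\}\subset\Omega'\subset\Omega$, which has uniformly rectifiable boundary and satisfies the weak local John condition.
\end{itemize}
The constants in either statement depend only on those in the other, on $n,\lambda,M$, and on the regularity and corkscrew constants of $\Omega$. Under {\rm(a)} one can also arrange that $\dist(x,\partial\Omega')\le\rho(x)$ for all $x\in\pom$.
\end{theorem}

When $\rho\equiv0$, the set $\Omega'$ is $\Omega$ itself. The standard models of homogenization satisfy \eqref{H} in all domains at once.

\begin{corollary}\label{cor}
The equivalence of {\rm(a)} and {\rm(b)} holds for every corkscrew open set with Ahlfors regular boundary and $\rho\le\diam\pom$ on $\pom$ in each of the following cases.
\begin{itemize}
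\item[1)] $A_1$ is $\Z^{n+1}$-periodic and $\rho\equiv1$.
\item[2)] $A_1$ is a symmetric, $\Z^{n+1}$-stationary random field with unit range of dependence. Here $\rho$ is a random scale function, not depending on $\Omega$, with $\mathbb P(\rho(x)>R)\le Ce^{-R^c}$. The conclusion holds almost surely for all $\Omega$ simultaneously, with deterministic constants.
\end{itemize}
\end{corollary}

The constants do not depend on the size of $\Omega$, so the number of scales between the period and the diameter is arbitrary. In the random case the set may be chosen after the medium is known.

For the Laplacian and $\rho\equiv0$, Theorem \ref{main} is the characterization of Azzam, Hofmann, Martell, Mourgoglou and Tolsa \cite{AHMMT}, which we use. The necessity of uniform rectifiability goes back to \cite{HLMN} and \cite{MT}, and its qualitative form to \cite{AHM}. For general measurable coefficients both implications fail: elliptic measure can be singular on a smooth boundary \cite{CFK}, and comparable to length on a purely unrectifiable planar Cantor set \cite{DM}. Periodicity places no restriction on the coefficients inside one cell, and accordingly we make no claim below the scale $\rho$.

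The closest work on variable coefficients falls into three groups. 1) Rectifiability has been deduced from absolute continuity for H\"older coefficients \cite{PPT}, for Dahlberg--Kenig--Pipher operators in uniform domains \cite{HMMTZ}, and for related classes without connectivity \cite{CHM}. These results require the coefficients to be nearly constant on most Whitney cubes. A nonconstant periodic matrix violates this on every large cube. 2) In periodic media, estimates for the Dirichlet problem have been obtained in domains of given regularity; see Avellaneda--Lin \cite{AL}, Kenig--Shen \cite{KS} for Lipschitz domains, and Shen--Zhuge \cite{SZ} for scales above the period. We know of no earlier converse in this setting. 3) The perturbation theorem of Fefferman, Kenig and Pipher \cite{FKP} assumes \eqref{H}, with $\rho\equiv0$, for $\sup_{B_Q}|A_1-A_0|$ in place of $\alpha_Q$; see \cite{FP} for extensions. David, Gloria, Mayboroda and Qi \cite{DGMQ} proposed to replace pointwise closeness by closeness in the sense of homogenization. They carried this out for locally periodic coefficients in a half-space, when the number of periods per Whitney cube grows exponentially with the generation.

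The next theorem does this in general, and it is the analytic part of Theorem \ref{main}. Neither matrix has to be constant.

\begin{theorem}\label{stab}
Let $\pom$ be Ahlfors regular, let $\rho$ be a scale function, and assume \eqref{H}. Then $\omega_0$ is weak-$A_\infty$ above $\rho$ if and only if $\omega_1$ is, with quantitative control of the constants.
\end{theorem}

In the model of \cite{DGMQ} it shows that polynomial growth of the number of periods is enough (Section \ref{secex}). Since $\alpha(B)\lesssim\sup_B|A_1-A_0|$, the examples in \cite[Section 4]{FKP} show that the exponent $2$ in \eqref{H} cannot be increased.

To prove Theorem \ref{stab} we glue local approximations of $\log h$, where $h$ is a positive $L_0$-solution, and integrate against a Green function of $L_1$. The concavity of the logarithm absorbs the errors that are linear in $\alpha_Q$. The resulting inequality is a relative entropy bound, in the dual form of Donsker and Varadhan \cite{DV}. The use of approximation of solutions as the only input from homogenization comes from large-scale regularity theory \cite{AL}, \cite{AS}.

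We close this section with some standard facts. We use freely the interior estimates of Caccioppoli, De Giorgi and Moser \cite[Chapter 8]{GT}. For $p\in\Omega$, a nearest point of $\pom$ is denoted by $\hat p$. Call $\Omega$ {\it thick} if the Newtonian capacity of $\overline B(x,r)\setminus\Omega$ is at least $cr^{n-1}$ for $x\in\pom$ and $r<\diam\pom$. Sets with Ahlfors regular boundary are thick. Implicit constants may depend on $n$, $\lambda$ and the geometric constants of $\Omega$. For the next lemma see \cite{Bo}, \cite[Chapter 6]{HKM} and \cite[Section 2]{HL}. Its last part is a comparison with the fundamental solution.

\begin{lemma}\label{bour}
Let $\Omega$ be thick, let $\omega$ be $\omega_0$ or $\omega_1$, let $z\in\Omega$, and let $E\subset\pom$ be Borel.
\begin{itemize}
\item[1)] If $a>0$ and $\delta(z)\le\Lambda\diam\pom$, then $\omega^z(B(\hat z,a\delta(z)))\ge c(a,\Lambda)>0$.
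\item[2)] $\omega^z(E)\lesssim(\delta(z)/\dist(z,E))^\gamma$ for some $\gamma>0$.
\item[3)] If $E\subset B(p,R)$, then $\omega^z(E)\lesssim(R/|z-p|)^{n-1}$.
\end{itemize}
\end{lemma}

\section{Good cubes, a stopped Green function}\label{secgreen}

Let $\{\zeta_Q\}$ be a smooth nonnegative partition of unity on $\Omega$, with $\zeta_Q$ supported in the interior of $2Q$ and $|\nabla\zeta_Q|\lesssim\delta_Q^{-1}$. Write $P\sim Q$ if $2P\cap2Q\ne\varnothing$. In that case $2Q\subset\frac1{16}B_Q$ and $\frac18B_Q\subset\frac14B_P$. The balls $\frac74B_Q$ have bounded overlap.

Fix $p\in\Omega$, a cube $Q_0\in\WW$ containing $p$, and a finite family $\GG\subset\WW$ of cubes that we call {\it good}. We stop the diffusion outside the good cubes by means of the potential
\[
V=\sum_{Q\notin\GG}\delta_Q^{-2}\,1_Q .
\]
Let $H$ be the completion of $C_c^\infty(\Omega)$ for the norm $(\int|\nabla\varphi|^2+V\varphi^2)^{1/2}$. It embeds in $L^{2^*}$, where $2^*=\frac{2(n+1)}{n-1}$. By the Lax--Milgram lemma there is $u\in H$ such that
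\begin{equation}\label{equ}
\int A_1\nabla\varphi\cdot\nabla u+\int\varphi\,d\nu=\fint_{Q_0}\varphi\qquad(\varphi\in H),\qquad\text{where }d\nu=Vu\,dx.
\end{equation}
Testing with the negative part of $u$ gives $u\ge0$. Testing with $\min(u/t,1)$ and letting $t\to0$ gives $\nu(\Omega)\le1$.

Call $Q$ {\it exceptional} if $\frac74B_Q$ meets $Q_0$. There are boundedly many such cubes, all of size comparable to $Q_0$. Put $g_Q=1$ if $Q$ is exceptional, and $g_Q=\delta_Q^{-2}\int_Qu$ otherwise. A bounded function $\varphi\in W^{1,2}_{loc}(\Omega)$ is {\it admissible} if $\sup_Q\delta_Q^2\fint_{2Q}|\nabla\varphi|^2<\infty$. Bounded solutions are admissible by Caccioppoli's inequality.

\begin{lemma}\label{lemu}
With constants depending only on $n$ and $\lambda$:
\begin{itemize}
\item[1)] For every $Q$,
\[
\sup_{\frac32B_Q}u+\delta_Q\Big(\fint_{2Q}|\nabla u|^2\Big)^{1/2}\lesssim\delta_Q^{1-n}g_Q .
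\]
If $Q$ is not exceptional, then $u\approx\delta_Q^{1-n}g_Q$ on $\frac32B_Q$, and hence $g_Q\lesssim g_P$ whenever $2P$ meets $\frac32B_Q$.
\item[2)] $\sum_{Q\notin\GG}g_Q\lesssim1$. In particular $\sum_{Q\in\WW}g_Q<\infty$.
\item[3)] Identity \eqref{equ} holds for all admissible $\varphi$, and for them
\begin{equation}\label{split}
\int A_1\nabla\varphi\cdot\nabla u=\sum_Q\int A_1\nabla\varphi\cdot\nabla(\zeta_Qu).
\end{equation}
\item[4)] $\nu$ is a probability measure, and $\int w\,d\nu=\fint_{Q_0}w$ for every bounded solution of $L_1w=0$ in $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
If $Q$ is not exceptional, then $-\dv A_1^T\nabla u+Vu=0$ in $\frac74B_Q$, where $0\le V\lesssim\delta_Q^{-2}$. So 1) follows from the Harnack and Caccioppoli inequalities. For exceptional cubes, take $\varphi=u$ in \eqref{equ} to get $\|u\|_{2^*}\lesssim\delta_{Q_0}^{(1-n)/2}$. Then apply local boundedness and Caccioppoli's inequality with the source $|Q_0|^{-1}1_{Q_0}$.

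If $Q\notin\GG$ is not exceptional, then $g_Q=\nu(Q)$. This gives 2).

For 3), apply \eqref{equ} to $\zeta_Q\varphi$ and sum over $Q$. By 1), the integrands corresponding to $Q$, here and in \eqref{split}, have $L^1$ norm at most $C(\varphi)g_Q$. So sums and integrals may be interchanged.

For a bounded solution $w$ every term on the right of \eqref{split} vanishes. This gives the identity in 4), and $w=1$ gives $\nu(\Omega)=1$.
\end{proof}

The next lemma is the usual bound for the Green function by elliptic measure, obtained from Bourgain's estimate and the maximum principle as in \cite{AHM}.

\begin{lemma}\label{lemg}
If $\Omega$ is thick, $Q$ is not exceptional and $\delta_Q\le\Lambda\diam\pom$, then $g_Q\le C(\Lambda)\,\omega_1^p(\Delta_Q)$.
\end{lemma}

\begin{proof}
Exhaust $\Omega$ by open sets $D_j\Subset\Omega$ containing $Q$, and let $z_j\in W^{1,2}_0(D_j)$ solve $L_1z_j=\delta_Q^{-2}1_Q$. The Green function of $D_j$ is at most $C|x-y|^{1-n}$, so $0\le z_j\le C$. By Lemma \ref{bour} and Harnack's inequality, $w(x)=\omega_1^x(\Delta_Q)$ is bounded below on $Q$. Hence, for a suitable $C(\Lambda)$, the function $(z_j-C(\Lambda)w)_+\in W_0^{1,2}(D_j)$ vanishes on $Q$. Using it as a test function, we find $z_j\le C(\Lambda)w$.

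The increasing limit $z$ of the $z_j$ is admissible and solves the same equation in $\Omega$. By \eqref{split} and \eqref{equ},
\[
g_Q=\int A_1\nabla z\cdot\nabla u\le\fint_{Q_0}z\le C(\Lambda)\fint_{Q_0}w\lesssim C(\Lambda)\,w(p).\qedhere
\]
\end{proof}

\section{Gluing of solutions. The estimate of $\log h$}

We keep the notation of Section \ref{secgreen}. For a bounded positive $L_1$-solution $h$, Lemma \ref{lemu} and Jensen's inequality give $\int\log h\,d\nu\le\log\fint_{Q_0}h$. For $L_0$-solutions the same holds up to an error that is quadratic in $\alpha$. No assumption on $\Omega$ is needed.

\begin{lemma}\label{lemlog}
Let $L_0h=0$ in $\Omega$, with $0<\inf h\le\sup h<\infty$. Then
\[
\int\log h\,d\nu\le\log h(p)+C+C\sum_{Q\in\GG}\alpha_Q^2\,g_Q,\qquad C=C(n,\lambda).
\]
\end{lemma}

\begin{proof}
Put $h_Q=h(x_Q)$, $o_Q=\osc_{B_Q}\log h$ and $e_Q=\alpha_Qo_Q$. By Harnack's inequality, $h\approx h_Q$ on $\frac32B_Q$, $o_Q\lesssim1$, and $\osc_{B_Q}h\approx o_Qh_Q$.

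{\it Step 1: local approximation.} For each $Q$ there is a solution of $L_1v_Q=0$ in $\frac12B_Q$ with
\begin{equation}\label{vq}
\fint_{\frac12B_Q}|v_Q-h|\lesssim e_Qh_Q,\qquad v_Q\approx h_Q\ \text{ on }\tfrac14B_Q .
\end{equation}
Indeed, let $v$ be given by the definition of $\alpha_Q$. Both $v$ and $h$ have scale invariant H\"older norm at most $Ch_Q$ on $\frac38B_Q$. So there is $\alpha_*=\alpha_*(n,\lambda)>0$ such that $\alpha_Q\le\alpha_*$ implies $|v-h|\le h/2$ on $\frac14B_Q$. In that case take $v_Q=v$. If $\alpha_Q>\alpha_*$, take the constant $v_Q=h_Q$.

Set $\psi_Q=\log v_Q$ on $\frac14B_Q$, and $\psi=\sum_Q\zeta_Q\psi_Q$. Then $|\psi-\log h|\le C$, the function $\psi$ is admissible, and
\begin{equation}\label{l1}
\fint_{2Q}|\psi_Q-\log h|\lesssim e_Q .
\end{equation}
If $P\sim Q$, then $v_P-v_Q$ is an $L_1$-solution in $\frac18B_Q$. By \eqref{vq}, local boundedness and Caccioppoli's inequality,
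\[
\sup_{2Q}|v_P-v_Q|+\delta_Q\Big(\fint_{2Q}|\nabla(v_P-v_Q)|^2\Big)^{1/2}\lesssim(e_P+e_Q)h_Q .
\]
Since $v_P\approx v_Q\approx h_Q$ and $\delta_Q^2\fint_{2Q}|\nabla v_Q|^2\lesssim h_Q^2$, the same bound, without the factor $h_Q$, holds for $\psi_P-\psi_Q$. On $2Q$ we have $\psi-\psi_Q=\sum_{P\sim Q}\zeta_P(\psi_P-\psi_Q)$. Therefore
\begin{equation}\label{glue}
\delta_Q\Big(\fint_{2Q}|\nabla(\psi-\psi_Q)|^2\Big)^{1/2}\lesssim\tilde e_Q:=\sum_{P\sim Q}e_P\lesssim1 .
\end{equation}

{\it Step 2: the gain from concavity.} Let
\[
I=\int A_1\nabla\psi\cdot\nabla u,\qquad J=\int u\,|\nabla\psi|^2,\qquad T=\sum_{Q\in\WW}\alpha_Q^2g_Q .
\]
All three are finite by Lemma \ref{lemu}. Testing $L_1v_Q=0$ with $\zeta_Qu/v_Q$ gives
\[
\int A_1\nabla\psi_Q\cdot\nabla(\zeta_Qu)=\int\zeta_Qu\,A_1\nabla\psi_Q\cdot\nabla\psi_Q\ge\lambda\int\zeta_Qu\,|\nabla\psi_Q|^2 .
\]
We replace $\psi_Q$ by $\psi$ on both sides, using \eqref{glue} and Lemma \ref{lemu}, and obtain
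\[
\int A_1\nabla\psi\cdot\nabla(\zeta_Qu)\ge\frac\lambda2\int\zeta_Qu\,|\nabla\psi|^2-Cg_Q\tilde e_Q .
\]
Now sum over $Q$ by \eqref{split}. Let $\sum'$ denote summation over the non-exceptional cubes. For these $g_Q\lesssim g_P$ when $P\sim Q$, while the exceptional cubes contribute $O(1)$. Thus
\begin{equation}\label{I}
I\ge\frac\lambda2J-C-C\sum\nolimits'g_Q\,\alpha_Q\,o_Q .
\end{equation}

{\it Step 3: absorption.} By local boundedness, $\osc_{B_Q}h\lesssim\fint_{\frac32B_Q}|h-c|$ for every constant $c$. Since $h\approx h_Q$ on $\frac32B_Q$, it follows from \eqref{l1} and Poincar\'e's inequality that
\[
o_Q\lesssim\inf_c\fint_{\frac32B_Q}|\log h-c|\lesssim\delta_Q\Big(\fint_{\frac32B_Q}|\nabla\psi|^2\Big)^{1/2}+\sum_{P:\,2P\cap\frac32B_Q\ne\varnothing}\alpha_P .
\]
Square this, multiply by $g_Q$, and use part 1) of Lemma \ref{lemu}. The result is $\sum'g_Qo_Q^2\lesssim J+T$. By Cauchy--Schwarz, the last sum in \eqref{I} is at most $CT^{1/2}(J+T)^{1/2}$. Hence $I\ge-C-CT$.

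Finally, \eqref{equ} gives $\int\psi\,d\nu=\fint_{Q_0}\psi-I\le\log h(p)+C+CT$. The cubes outside $\GG$ contribute $O(1)$ to $T$, by part 2) of Lemma \ref{lemu}. Since $|\psi-\log h|\le C$ and $\nu$ is a probability measure, the lemma follows.
\end{proof}

For $x\in\pom$, $K\ge1$ and $r>0$ consider the conical sum
\[
S_{K,r}(x)=\sum\big\{\alpha_Q^2:\ Q\in\WW,\ |x-x_Q|\le K\delta_Q,\ \rho(x_Q)\le\delta_Q\le Kr\big\}.
\]
A suitable choice of the good cubes now gives the key comparison.

\begin{theorem}\label{key}
Let $\Omega$ be thick and let $\rho$ be a scale function. For each $\theta\in(0,1)$ there is $K$, depending only on $\theta,n,\lambda$ and the thickness constant, with the following property. Let $p\in\Omega$ with $r=\delta(p)<\diam\pom$, and let $E\subset\pom\cap B(p,r/\theta)$ be a Borel set with $\omega_1^p(E)\ge\theta$ and $S_{K,r}\le N$ on $E$. Then
\[
\omega_0^p(E^\rho)\ge e^{-K(1+N)} .
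\]
\end{theorem}

\begin{proof}
It suffices to treat $\rho>0$. For $\rho\equiv0$, pass to a compact subset of $E$ of measure at least $\theta/2$, apply the result with the constant scale function $t$, and let $t\to0$. In this proof constants may depend on $\theta$.

Let $w(x)=\omega_1^x(E)$. By Harnack's inequality, $\fint_{Q_0}w\ge2\theta_1$ with $\theta_1\approx\theta$. Let $\FF$ be the family of Whitney cubes with $\sup_Qw>\theta_1$. By parts 2) and 3) of Lemma \ref{bour} there is $K_1$ such that
\[
\dist(x_Q,E)<K_1\delta_Q\quad\text{and}\quad\delta_Q\le K_1r\qquad\text{for }Q\in\FF .
\]
Put $a=1/(2K_1+4)$ and
\[
\GG=\{Q\in\FF:\ \delta_Q\ge a\rho(x_Q)\}.
\]
This family is finite. Let $\nu$ be the corresponding measure. From $\int w\,d\nu\ge2\theta_1$ we see that the cubes of $\FF$ have total $\nu$-measure at least $\theta_1$. The good cubes have $\nu$-measure zero. So the set $Z=\bigcup_{Q\in\FF\setminus\GG}Q$ has $\nu(Z)\ge\theta_1$.

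If $Q\in\FF\setminus\GG$ and $y\in\Delta_Q$, then $\dist(y,E)<(K_1+2)\delta_Q<\rho(x_Q)/2<\rho(y)$. Thus $\Delta_Q\subset E^\rho$. By Lemma \ref{bour}, the function $h(x)=\omega_0^x(E^\rho)$ satisfies $h\ge c_1>0$ on $Z$.

Next, by Lemma \ref{lemg},
\[
\sum_{Q\in\GG}\alpha_Q^2g_Q\lesssim1+\int\sum_{Q\in\GG:\,y\in\Delta_Q}\alpha_Q^2\ d\omega_1^p(y).
\]
Fix $y$ for which the inner sum is not empty. Let $P$ be a cube in it with least $\delta_P$, and take $x\in E$ with $|x-x_P|\le K_1\delta_P$. Every $Q$ in the sum satisfies $|x-x_Q|\le(K_1+4)\delta_Q$. If $K\ge K_1+4$, the cubes with $\delta_Q\ge\rho(x_Q)$ therefore contribute at most $S_{K,r}(x)\le N$. The others have $a\rho(x_Q)\le\delta_Q<\rho(x_Q)$ and $|y-x_Q|<2\delta_Q$. For them $\delta_Q\approx\rho(y)$, so their number is bounded. Hence $\sum_{Q\in\GG}\alpha_Q^2g_Q\lesssim1+N$.

If $h(p)\ge c_1$ there is nothing to prove. Otherwise take $t\in(h(p),c_1)$ and apply Lemma \ref{lemlog} to $h+t$:
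\[
\log t+\theta_1\log\frac{c_1}t\le\int\log(h+t)\,d\nu\le\log(2t)+C(1+N).
\]
So $t\ge c_1e^{-C'(1+N)}$. Let $t\to h(p)$ and take $K$ large enough.
\end{proof}

\section{Elliptic measure: its stability and the rectifiability of the boundary}\label{secrect}

Assume that $\pom$ is Ahlfors regular. We begin with three elementary remarks.

First, if $\rho(\hat p)\ge\delta(p)/4$, then \eqref{BL} holds at $p$ for either operator, once $\theta$ is small. Indeed, $F$ must meet $B(\hat p,\delta(p)/16)$. Then $F^\rho$ contains all boundary points of that ball, and Lemma \ref{bour} applies. So in checking \eqref{BL} we may assume that $\rho(\hat p)<\delta(p)/4$, and hence that
\begin{equation}\label{small}
\rho(x)\le\tfrac13\delta(p)+\tfrac1{100}|x-p|\qquad(x\in\R^{n+1}).
\end{equation}
Second, by the Vitali covering lemma, any finite measure $\mu$ satisfies
\begin{equation}\label{weak}
\sigma\big(\{x:\ \mu(B(x,6t))>\kappa t^n\text{ for some }t>0\}\big)\lesssim\|\mu\|/\kappa .
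\end{equation}
The same holds for any other Ahlfors regular measure in place of $\sigma$. Third, by lower regularity, for each $\Lambda$ there is $\kappa(\Lambda)>0$ such that, if $x\in\R^{n+1}$ and $0<\rho(x)\le\Lambda\diam\pom$, then
\begin{equation}\label{fill}
\sigma\big(B(x,6\rho(x))\setminus F\big)\le\kappa(\Lambda)\rho(x)^n\quad\Longrightarrow\quad\pom\cap B(x,4\rho(x))\subset F^\rho .
\end{equation}

\begin{proof}[Proof of Theorem \ref{stab}]
The hypothesis is symmetric in $L_0$ and $L_1$. Suppose that $\omega_1$ satisfies \eqref{BL} with constant $\theta$, and let $K$ be the constant of Theorem \ref{key} for $\theta/2$. We verify \eqref{BL} for $\omega_0$ with a small constant $\theta_0<\theta/4$.

Let $r=\delta(p)<\diam\pom$, assume \eqref{small}, and suppose that the measure $\mu=\sigma|_{B(p,r/\theta_0)\setminus F}$ has mass at most $\theta_0r^n$. By \eqref{H} and Fubini's theorem,
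\[
\int_{B(p,r/\theta)}S_{3K,r}\,d\sigma\le C(\theta)Mr^n .
\]
Let $F_1$ be the set of $x\in F\cap B(p,r/\theta)$ such that $S_{3K,r}(x)\le N$ and $\mu(B(x,6t))\le\kappa(1/\theta)t^n$ for all $t>0$. If $N$ is large and $\theta_0$ is small, Chebyshev's inequality and \eqref{weak} give $\sigma(B(p,r/\theta)\setminus F_1)\le\theta r^n$. Hence $E=F_1^\rho$ has $\omega_1^p(E)\ge\theta$. By \eqref{small}, $\rho\le r/(2\theta)$ on $F_1$, and so $E\subset B(p,2r/\theta)$.

Let $y\in E$, and take $x\in F_1$ with $|x-y|\le\rho(y)$. If $Q$ occurs in $S_{K,r}(y)$, then $\rho(y)\le(1+K/100)\delta_Q$, so $Q$ also occurs in $S_{3K,r}(x)$. Thus $S_{K,r}\le N$ on $E$, and Theorem \ref{key} gives $\omega_0^p(E^\rho)\ge e^{-K(1+N)}$.

It remains to see that $E^\rho\subset F^\rho$. This is clear if $\rho\equiv0$. Otherwise each point of $E^\rho$ lies in $B(x,3\rho(x))$ for some $x\in F_1$. Since $B(x,6\rho(x))\subset B(p,r/\theta_0)$, we conclude by \eqref{fill}.
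\end{proof}

We now recall the known results that we need. An elliptic measure is {\it locally in weak-$A_\infty$} if
\[
\omega^p(F)\le C\Big(\frac{\sigma(F)}{\sigma(B)}\Big)^s\omega^p(2B)
\]
for all balls $B$ centered on $\pom$ of radius less than $\frac14\diam\pom$, all $p\in\Omega\setminus4B$ and all Borel sets $F\subset B\cap\pom$. This implies \eqref{BL} with $\rho\equiv0$: take $B=B(\hat p,\delta(p)/5)$ and use Lemma \ref{bour}.

Conversely, apply \eqref{BL} at the point of the segment $[p,\hat p]$ at distance $\theta\delta(p)$ from $\hat p$, and use Harnack's inequality. We get $\omega^p(F)\ge c$ whenever $F$ omits only a small proportion of $\pom\cap B(\hat p,10\delta(p))$. By the criterion of Bennewitz and Lewis \cite{BL}, in the form given in \cite[Section 3]{HL}, this property implies that $\omega$ is locally in weak-$A_\infty$. After a linear change of variables, the main theorem of \cite{AHMMT} therefore reads as follows.

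\begin{theorem}[Azzam, Hofmann, Martell, Mourgoglou, Tolsa]\label{ahmmt}
Let $A_0$ be constant, and let $D$ be a corkscrew open set with Ahlfors regular boundary. The elliptic measure of $L_0$ in $D$ satisfies \eqref{BL} with $\rho\equiv0$ if and only if $\partial D$ is uniformly rectifiable and $D$ satisfies the weak local John condition. The equivalence is quantitative.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{stab} we may replace $\omega_1$ by $\omega_0$ in (a). If $\rho\equiv0$ we are then done by Theorem \ref{ahmmt}, so let $\rho>0$. We write $\delta'$, $\sigma'$ and $\omega'$ for the distance to the boundary, the surface measure and the $L_0$-elliptic measure of $\Omega'$.

\smallskip
(b) $\Rightarrow$ (a). By Theorem \ref{ahmmt}, $\omega'$ satisfies \eqref{BL} with the zero scale function and some constant $\theta'$. Let $r=\delta(p)<\diam\pom$ and assume \eqref{small}. Then $p\in\Omega'$. Since $\delta\le\rho$ on $\partial\Omega'$, we have $r/2\le\delta'(p)\le r$. Also $\delta'(p)<\diam\partial\Omega'$. Indeed, if $\partial\Omega'$ is bounded, then either $\Omega'$ is bounded, or its complement is a compact set containing $\pom$.

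Suppose that $\mu=\sigma|_{B(p,r/\theta)\setminus F}$ has mass at most $\theta r^n$, where $\theta$ is small compared with $\theta'$. Let
\[
F'=\big\{y\in\partial\Omega'\cap B(p,\delta'(p)/\theta'):\ \mu(B(y,6\rho(y)))\le\kappa(1/\theta')\rho(y)^n\big\}.
\]
By \eqref{weak} for $\sigma'$ and \eqref{BL} for $\omega'$, we have $\omega'^p(F')\ge\theta'$. If $y\in F'$, then $\pom\cap B(y,4\rho(y))\subset F^\rho$ by \eqref{fill}, and $\delta(y)\le\rho(y)$. So Lemma \ref{bour} gives $\omega_0^z(F^\rho)\ge c(\theta')$ for all $z\in\Omega$ near $y$. By the maximum principle in $\Omega'$, $\omega_0^p(F^\rho)\ge c(\theta')\theta'$.

\smallskip
(a) $\Rightarrow$ (b). Let $\omega_0$ satisfy \eqref{BL} with constant $\theta$. Put $d=\sqrt{n+1}$, and let $\eta>0$ be small. It will be fixed in Step 4, and the constants in Steps 1--3 do not depend on it.

{\it Step 1: the set $\Omega'$.} Let $\DD$ be the family of maximal closed dyadic cubes $I$ with side length $\ell(I)\le\eta\inf_I\rho$. It is a locally finite tiling of $\R^{n+1}$, and $\eta\rho/3\le\ell(I)\le\eta\rho$ on $I$. Call $I$ {\it kept} if $I\subset\Omega$, and {\it removed} otherwise. Let $\Omega'$ be the complement of the union of the removed cubes. Then
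\begin{equation}\label{incl}
\{z\in\Omega:\delta(z)>d\eta\rho(z)\}\subset\Omega'\subset\Omega,\qquad\delta\le d\eta\rho\ \text{ on }\partial\Omega' .
\end{equation}
In particular $\diam\partial\Omega'\le2\diam\pom$.

{\it Step 2: small scales.} Let $y\in\partial\Omega'$ and let $t\le\eta\rho(y)/4$ be dyadic. Every dyadic cube of side $t$ meeting $B(y,10dt)$ lies in a cube of $\DD$, and we call it kept or removed accordingly. The point $y$ belongs to cubes of both kinds. Join a kept cube within distance $t$ of $y$ to a removed cube containing $y$ by a shortest chain of cubes sharing faces, and stop at the first removed cube. This gives a chain of boundedly many kept cubes in $B(y,4dt)$, the last of which has a face contained in $\partial\Omega'$. Consequently lower regularity and the corkscrew condition hold for $\Omega'$ at radii $\lesssim\eta\rho(y)$. Upper regularity at these radii is clear.

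We also obtain constants $\kappa_0,c_0>0$ with the following property. If $z\in\Omega'$ has nearest point $y\in\partial\Omega'$ and $\delta'(z)\le4d\eta\rho(y)$, then
\begin{equation}\label{loc}
\sigma'\big(B(y,\delta'(z))\setminus F'\big)\le\kappa_0\,\delta'(z)^n\quad\Longrightarrow\quad\omega'^z(F')\ge c_0 .
\end{equation}
To see this, let $t$ be the largest dyadic number not exceeding $\delta'(z)/(16d)$. Start the chain at a cube containing the point of $[y,z]$ at distance $t$ from $y$. Harnack's inequality, in $B(z,\delta'(z))$ and along the chain, moves the pole to the center of the last kept cube. The Poisson kernel of $L_0$ in that cube is bounded below by $ct^{-n}$ on the middle part of each face. The maximum principle gives \eqref{loc}.

{\it Step 3: regularity and corkscrews at large scales.} Let $y\in\partial\Omega'$ and $C_1\eta\rho(y)\le r<\diam\partial\Omega'$, with $C_1$ large. The set $\partial\Omega'\cap B(y,r)$ is covered by the boundaries of those $I\in\DD$ which meet both $\pom$ and $B(y,r)$. For them $\ell(I)\lesssim r$ and $\ell(I)^n\lesssim\sigma(3I)$, and the cubes $3I$ have bounded overlap. Hence $\sigma'(B(y,r))\lesssim r^n$.

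For $x\in\pom$, the corkscrew condition and \eqref{incl} show that $B(x,C_2\eta\rho(x))$ meets $\Omega'$, if $C_2$ is large. Since $x\notin\Omega'$, this ball meets $\partial\Omega'$. This proves the last assertion of the theorem, and by Step 2 it gives
\[
\sigma'\big(B(x,2C_2\eta\rho(x))\big)\gtrsim(\eta\rho(x))^n .
\]
Take $x_0\in\pom$ with $|x_0-y|\le d\eta\rho(y)$. For $x\in\pom\cap B(x_0,r/4)$ the balls just considered lie in $B(y,r)$. By Vitali's lemma, $\sigma'(B(y,r))\gtrsim\sigma(B(x_0,r/4))\gtrsim r^n$. Finally, by \eqref{incl}, the concentric half of a corkscrew ball for $\Omega$ in $B(x_0,r/4)$ lies in $\Omega'$. So $\Omega'$ is corkscrew and has Ahlfors regular boundary.

{\it Step 4: elliptic measure in $\Omega'$.} By Theorem \ref{ahmmt} it remains to verify \eqref{BL} for $\omega'$, with the zero scale function and a small constant $\theta'$. Let $p\in\Omega'$ have nearest point $y\in\partial\Omega'$, and let $r=\delta'(p)$. Moving $p$ toward $y$ and using Harnack's inequality, we may assume that $r<\frac12\diam\pom$. If $r\le\rho(y)$, a further such move, at a cost depending on $\eta$, reduces the claim to \eqref{loc}. So let $r>\rho(y)$. Then $r\le\delta(p)\le2r$.

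Suppose that $\mu=\sigma'|_{B(p,r/\theta')\setminus F'}$ has mass at most $\theta'r^n$, and put
\[
F=\big\{x\in\pom\cap B(p,\delta(p)/\theta):\ \mu(B(x,6\rho(x)))\le\kappa_0(\eta\rho(x)/3)^n\big\}.
\]
If $\theta'$ is small in terms of $\theta$ and $\eta$, the balls $B(x,6\rho(x))$, $x\in F$, lie in $B(p,r/\theta')$, and \eqref{weak} shows that $F$ satisfies the hypothesis of \eqref{BL}. Thus $w(z)=\omega_0^z(F^\rho)$ has $w(p)\ge\theta$.

We compare $w$ with $h(z)=\omega'^z(F')$ in
\[
U=\{z\in\Omega:\ \delta(z)>2d\eta\rho(z)\}.
\]
This set contains $p$, and $\overline U\subset\Omega'$. Let $z\in\partial U$. By \eqref{incl}, $\frac12d\eta\rho(z)\le\delta'(z)\le2d\eta\rho(z)$. There are two cases.

If $\dist(z,F)\ge3\rho(z)$, then $F^\rho$ misses $B(z,\rho(z))$, and Lemma \ref{bour} gives $w(z)\le C\eta^\gamma$. We fix $\eta$ so that this is at most $\theta/2$.

If $|z-x|<3\rho(z)$ for some $x\in F$, then the ball in \eqref{loc} lies in $B(x,6\rho(x))$, and $\delta'(z)\ge\eta\rho(x)/3$. So $h(z)\ge c_0$.

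In both cases $w\le\theta/2+h/c_0$ at $z$. Also $w\to0$ at infinity, because $F^\rho$ is bounded. By the maximum principle the inequality holds at $p$, and so $\omega'^p(F')\ge c_0\theta/2$.
\end{proof}

Theorem \ref{key} also has a qualitative consequence, for which Ahlfors regularity is not needed.

\begin{corollary}
Let $\Omega$ be bounded, connected and thick, and let $E\subset\pom$ be Borel. Suppose that $\sum_{|x-x_Q|\le K\delta_Q}\alpha_Q^2<\infty$ for all $x\in E$ and all $K$. Then $\omega_0^p|_E$ and $\omega_1^p|_E$ are mutually absolutely continuous. If moreover $A_0$ is constant, $\HH^n(E)<\infty$ and $\omega_1^p|_E\ll\HH^n|_E$, then $\omega_1^p|_E$ is $n$-rectifiable.
\end{corollary}

\begin{proof}
Let $E'\subset E$ have $\omega_1^p(E')>0$, and let $r=\delta(p)$. Choose $\theta$ with $\omega_1^p(E')\ge2\theta$ and $\pom\subset B(p,r/\theta)$. Take $\rho\equiv0$ and $K$ as in Theorem \ref{key}. For large $N$ that theorem applies to $E'\cap\{S_{K,r}\le N\}$, so $\omega_0^p(E')>0$. The converse follows by symmetry.

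By the theorem of \cite{AHM}, harmonic measure is $n$-rectifiable on any set of finite $\HH^n$ measure on which it is absolutely continuous with respect to $\HH^n$. After a linear change of variables this applies to $\omega_0^p|_E$.
\end{proof}

\section{Periodic, locally periodic and random media}\label{secex}

It remains to check \eqref{H} in the examples. The estimate we need is a standard consequence of the two-scale expansion, localized as in \cite{DGMQ}. We make no attempt to optimize its exponent.

\begin{lemma}\label{per}
Let $B$ be a ball of radius $r$, covered by at most $N$ non-overlapping cubes. Suppose that on each cube $A_1$ is periodic with period at most $\ve r$, and that $A_0$ is the corresponding homogenized matrix. Then $\alpha(B)\le C(n,\lambda,N)\,\ve^{\beta}$, where $\beta=\beta(n,\lambda)>0$.
\end{lemma}

\begin{proof}
Let $r=1$ and let $\ve$ be small. Let $h$ solve one of the two equations in $B$, with $\osc_Bh\le1$. Let $u_i$ solve $L_iu_i=0$ in $B'=\frac34B$ with boundary data $h$, so that one of $u_0,u_1$ is $h$. By Meyers' interior and global estimates, $\|\nabla u_0\|_{L^q(B')}\lesssim1$ for some $q=q(n,\lambda)>2$.

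On each cube take the periodic correctors $\phi_k$ and the skew-symmetric flux correctors $\Sigma_k$. They satisfy $A_1(e_k+\nabla\phi_k)=A_0e_k+\dv\Sigma_k$, where $e_k$ are the coordinate vectors, and their $L^2(B)$ norms are $O(\ve)$. Let $\chi$ be a cutoff with $|\nabla\chi|\lesssim1/t$, which vanishes within distance $t$ of $\partial B'$ and of the faces of the cubes, and equals $1$ at distance greater than $2t$ from them. On its support $|\nabla u_0|+t|\nabla^2u_0|\lesssim1/t$. Summing over $k$, the function $v=u_0+\chi\phi_k\partial_ku_0$ satisfies
\[
\dv A_1\nabla v=\dv\big[(A_1\phi_k-\Sigma_k)\nabla(\chi\partial_ku_0)+(1-\chi)(A_1-A_0)\nabla u_0\big].
\]
The energy estimate for $v-u_1\in W^{1,2}_0(B')$ gives $\|u_1-u_0\|_{L^2(B')}\lesssim\ve t^{-2}+t^{1/2-1/q}$. Take $t=\ve^{1/3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Ahlfors regularity, a ball of radius $R$ centered on $\pom$ contains the centers of at most $C(R/2^k)^n$ Whitney cubes with $\delta_Q\approx2^k$. So \eqref{H} holds as soon as $\rho\ge1$ and
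\begin{equation}\label{rate}
\alpha_Q\lesssim\delta_Q^{-\beta}\qquad\text{whenever }\delta_Q\ge\rho(x_Q).
\end{equation}
We take $A_0$ to be the homogenized matrix. In the periodic case \eqref{rate} is Lemma \ref{per}.

In the random case, let $q>2$ be the exponent of Meyers' estimate. For $z\in\Z^{n+1}$ and an integer $t\ge1$, call the ball $B=B(z,t)$ {\it regular} if, for every $f\in W^{1,q}(B)$, the solutions of $L_iu_i=0$ in $B$ with boundary data $f$ satisfy
\[
\fint_B|u_1-u_0|\le t^{1-\beta}\Big(\fint_B|\nabla f|^q\Big)^{1/q}.
\]
The quantitative homogenization theorem for the Dirichlet problem \cite[Chapter 2]{AKM} gives $\beta,c,C>0$ such that each of these balls is irregular with probability at most $Ce^{-t^c}$. With a large dimensional constant $C_n$, put
\[
\rho(x)=\max\Big\{C_n,\ \sup_{B(z,t)\text{ irregular}}\Big(10t-\frac{|x-z|}{100}\Big)\Big\}.
\]
For $R>C_n$, a union bound gives $\mathbb P(\rho(x)>R)\lesssim\sum_{t>R/10}t^{n+1}e^{-t^c}$. So $\rho$ is almost surely a scale function, and it has the stated tails.

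If $\delta_Q\ge\rho(x_Q)$, let $z$ be a lattice point nearest to $x_Q$ and let $t=\lfloor\delta_Q/3\rfloor$. Then $\frac12B_Q\subset B(z,t)\subset\frac34B_Q$. This ball is regular, since otherwise $\rho(x_Q)>\delta_Q$. Take for $f$ a bounded solution of either equation in $B_Q$. By the Meyers and Caccioppoli inequalities we obtain \eqref{rate}.
\end{proof}

Finally, consider the model of \cite{DGMQ}. There $\Omega$ is a half-space, and on each Whitney box $W_{kj}$ of side $2^k$, $k<0$, the matrix $A_1$ is periodic with period $\ve_{kj}2^k$ and $A_0$ is its homogenized matrix. Above height $1$ the two matrices are equal and constant. By Lemma \ref{per}, condition \eqref{H} holds with $\rho\equiv0$ if
\[
\sum_{k<0}\sup_j\ve_{kj}^{2\beta}<\infty,
\]
for instance if $\ve_{kj}\lesssim|k|^{-1/\beta}$. Elliptic measure is doubling in a half-space, so Theorem \ref{stab} shows that $\omega_1$ is in $A_\infty$ if and only if $\omega_0$ is. By \cite{KKPT}, this property is equivalent to the Carleson measure estimate for bounded solutions. In \cite{DGMQ} that estimate is transferred from $L_0$ to $L_1$ under the condition $\ve_{kj}\lesssim2^{-a|k|}$, with an exponent $a\ge1$.

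\end{document}
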